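\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\p{\partial}
\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cL{\mathcal{L}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Analyticity and the length spectrum]{Analyticity and the length spectrum of a convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a strictly convex planar domain of class $C^7$ with the same
length spectrum as a real analytic one is itself real analytic. This follows
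from an equivalence between the regularity of the boundary and the decay of
the differences between the lengths of billiard $q$-gons, valid in the
Sobolev, Gevrey and analytic classes. No symmetry, genericity or closeness to
an ellipse is assumed. The Dirichlet spectrum also detects analyticity under
the non-coincidence condition of Marvizi and Melrose, and unconditionally near
the disc.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the question of whether real analyticity of the
boundary is a spectral invariant of a convex planar domain. We answer it
affirmatively for the length spectrum, by showing that the lengths of the
periodic billiard orbits close to the boundary measure its regularity exactly.

The model for such a statement is Hill's operator $-d^2/dx^2+V$ with a periodic
potential. Its spectral gaps shrink at a rate dictated by the regularity of
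$V$, and the converse also holds. The gap lengths determine the Sobolev class
of $V$ by a theorem of Marchenko and Ostrovskii \cite{MO}, and they decay
exponentially if and only if $V$ is analytic by a theorem of Trubowitz
\cite{Tr}. General weights are treated in \cite{DM,Po}. For planar domains the
question is raised by rigidity theorems such as those of Colin de Verdi\`ere
\cite{CdV} and Zelditch \cite{Ze}. These recover the Taylor series of the
boundary at the ends of a bouncing ball orbit, so they have to assume that the
competing domain is analytic too.

We now describe the setting. A \emph{table} is a bounded convex domain
$\Omega\subset\R^2$ whose boundary is of class $C^7$ and has curvature
$\kappa>0$. Its perimeter is denoted by $\ell$. A periodic billiard orbit has
\emph{type} $(p,q)$ if it has $q$ reflections and winds $p$ times around the
boundary. Multiple covers are allowed, and we orient the orbit so that
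$2p\le q$. The \emph{length spectrum} $\cL(\Omega)$ is the closure of the set
of lengths of all periodic orbits. It carries no marking and no multiplicities.

\begin{Definition}
Let $t_q$ and $T_q$ be the infimum and the supremum of the lengths of the
orbits of type $(1,q)$. The $q$-th \emph{width} of $\Omega$ is
$\Delta_q:=T_q-t_q$.
\end{Definition}

Marvizi and Melrose \cite{MM} proved that $\Delta_q=O(q^{-\infty})$ for smooth
tables. Mart\'{\i}n, Ram\'{\i}rez-Ros and Tamarit-Sariol \cite{MRT} proved that
$\Delta_q$ is exponentially small for analytic tables, which is the implication
(1)$\Rightarrow$(2) below. Our main result is the converse.

\begin{Theorem}\label{main}
For a table $\Omega$ the following are equivalent:
\begin{enumerate}
\item $\p\Omega$ is real analytic;
\item $\Delta_q=O(e^{-aq})$ for some $a>0$;
\item $\cL(\Omega)\subset\cL(\Omega_0)$ for some real analytic table $\Omega_0$.
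\end{enumerate}
\end{Theorem}

Below the analytic class there is a sharp equivalence. Dilate $\Omega$ so that
$\int\kappa^{2/3}ds=1$, and parametrize the boundary by the Lazutkin coordinate
$x\in\R/\Z$, defined by $dx=\kappa^{2/3}ds$ \cite{La}. Put
\[
f(x):=\tfrac13\log\kappa(x)=\sum_{k\in\Z}\hat f(k)e^{2\pi ikx}.
\]
A \emph{weight} is a continuous, concave, non-decreasing function $\omega$ on
$[0,\infty)$ with $\omega(0)=0$. We write
\[
\|f\|_\omega^2:=\sum_{k\in\Z}(1+|k|)^{10}e^{2\omega(|k|)}|\hat f(k)|^2 .
\]
For every table $f$ is of class $C^5$, so $\|f\|_0<\infty$.

\begin{Theorem}\label{weighted}
Let $\Omega$ be a table and let $\omega$ be a weight with $\omega(t)=o(t)$ as
$t\to\infty$. Then
\[
\|f\|_\omega<\infty\quad\Longleftrightarrow\quad
\sum_{q\ge2}q^{14}e^{2\omega(q)}\Delta_q^2<\infty .
\]
\end{Theorem}

The weights $a\log(1+t)$ show that for $s\ge5$ one has $f\in H^s$ if and only
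if $\sum q^{2s+4}\Delta_q^2<\infty$. In particular $\p\Omega$ is smooth if and
only if $\Delta_q=O(q^{-\infty})$. The weights $at^{1/\alpha}$, $\alpha>1$,
show that $\p\Omega$ is of Gevrey class $\alpha$ if and only if
$\Delta_q=O(\exp(-aq^{1/\alpha}))$ for some $a>0$.

For the Laplacian there is the additional difficulty that different orbits of
equal length might cancel in the wave trace. It is usually excluded by the
\emph{non-coincidence condition} of \cite{MM}:

\smallskip
\noindent (N) some interval $(\ell-\eta,\ell)$ contains no length of an orbit
of type $(p,q)$ with $p\ge2$.
\smallskip

\begin{Theorem}\label{laplace}
Let $\Omega_0$ be a real analytic table, and let $\Omega$ be a bounded
connected smooth planar domain with the same Dirichlet spectrum. Then
$\p\Omega$ is real analytic in each of the following cases:
\begin{enumerate}
\item $\Omega$ is a table satisfying {\rm (N)};
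\item $\Omega_0$ belongs to a certain $C^\infty$ neighbourhood of the unit disc.
\end{enumerate}
\end{Theorem}

We do not know how to remove (N) from the first case. It is not needed in
Theorems \ref{main} and \ref{weighted}.

The extreme case of vanishing widths is the rational integrability that appears
in work on the Birkhoff conjecture \cite{ADK,KS}.

\begin{Corollary}\label{integrable}
Suppose that for all large $q$, every boundary point of the table $\Omega$ lies
on an orbit of type $(1,q)$. Then $\p\Omega$ is real analytic.
\end{Corollary}

To first order, the $q$-gons respond to the $q$-th Fourier mode of a
perturbation in the Lazutkin coordinate. This observation is basic in the work
of Avila, De Simoi and Kaloshin \cite{ADK} and of De Simoi, Kaloshin and Wei
\cite{DKW}. The errors there are polynomial in $1/q$, whereas we need them to be
smaller than a Fourier coefficient that may itself be exponentially small. The
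main new ingredient is Proposition \ref{key}, a nonlinear estimate whose error
gains a factor $1/q$ in every weighted norm, uniformly in the weight. To prove
it we add the dyadic blocks of $f$ one at a time and estimate the effect of each
on its own complex strip, in the spirit of Moser's analytic smoothing \cite{Mo}.
The use of a Lyapunov--Schmidt reduction, and the device of flattening a weight
at low frequencies, follow the treatment of Hill's operator in \cite{DM,Po}.

The plan of the paper is as follows. Section 2 collects facts about short
chords. Section 3 reduces the $q$-gons to the critical points of a function of
one variable, and Section 4 estimates the oscillation of that function.
Theorems \ref{main} and \ref{weighted} and Corollary \ref{integrable} are proved
in Section 5, and Theorem \ref{laplace} in Section 6.

\section{Preliminaries}

Any real $1$-periodic function $f$ defines a plane curve $\gamma$, not
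necessarily closed, by
\begin{equation}\label{curve}
\gamma'=e^{-2f}(\cos\psi,\sin\psi),\qquad \psi'=e^{f}.
\end{equation}
Its curvature is $e^{3f}$ and $x$ is its Lazutkin coordinate. If $f$ comes from
a table, then $\gamma$ is the boundary of that table up to a rigid motion. Let
\[
D(x,h):=\int_x^{x+h}|\gamma'(y)|\,dy-|\gamma(x+h)-\gamma(x)|
\]
be the difference between an arc and its chord. It is $1$-periodic in $x$.

We need a formula for $D$ that makes sense for complex data. For
$\phi\in C([0,1];\mathbb C)$ put $\Psi(v)=\int_0^ve^{\phi}$ and
\[
A=\int_0^1e^{-2\phi},\qquad
B=\int_0^1\!\!\int_0^1e^{-2\phi(v)-2\phi(w)}\,
\frac{1-\cos\big(h\Psi(v)-h\Psi(w)\big)}{h^2}\,dv\,dw .
\]
When $\phi(v)=f(x+hv)$, the arc has length $hA$, and by \eqref{curve} the square
of the chord is $h^2(A^2-h^2B)$. Hence
\begin{equation}\label{D}
D(x,h)=h^3\,\cD\big(h,f(x+h\,\cdot)\big),\qquad
\cD(h,\phi):=\frac{B}{A\big(1+\sqrt{1-h^2B/A^2}\big)} .
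\end{equation}
Given $M$, the functional $\cD$ is holomorphic, with bounded derivatives of each
order, on the set where $\|\phi\|_\infty\le M$ and both $|h|$ and
$\|\phi-\phi(0)\|_\infty$ are sufficiently small in terms of $M$. It is even in
$h$. Differentiating $A$ and $B$ and using Fubini's theorem, we see that its
differential in $\phi$ has the form
\begin{equation}\label{density}
d_\phi\cD(h,\phi)\,\zeta=\int_0^1K(h,\phi;v)\,\zeta(v)\,dv,
\end{equation}
where $(h,\phi)\mapsto K(h,\phi;\cdot)\in C[0,1]$ is also holomorphic with
bounded derivatives on this set.

\begin{Lemma}\label{kernel}
For every constant $c$ we have $\cD(0,c)=1/24$ and
\[
K(0,c;v)=K(v):=\tfrac32v(1-v)-\tfrac14 .
\]
Moreover $\int_0^1K\,dv=\int_0^1vK\,dv=0$, and
$\int_0^1K(v)e^{2\pi inv}dv=-3/(4\pi^2n^2)$ for integers $n\ne0$.
\end{Lemma}

\begin{proof}
At $h=0$ we have
\[
\cD(0,\phi)=\frac{B}{2A}=\frac12\int_0^1(\Psi-\Psi_*)^2e^{-2\phi}\,dv,
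\]
where $\Psi_*$ is the mean of $\Psi$ with respect to $e^{-2\phi}dv$. This does
not change when a constant is added to $\phi$, so we may take $c=0$. Then
$\Psi(v)=v$ and $\Psi_*=1/2$, which gives the value $1/24$. The variation of
$\Psi_*$ does not contribute to the differential, which is therefore
\[
\int_0^1\big(v-\tfrac12\big)\int_0^v\zeta(w)\,dw\,dv
-\int_0^1\big(v-\tfrac12\big)^2\zeta(v)\,dv=\int_0^1K\zeta\,dv .
\]
The integrals of $K$ are elementary.
\end{proof}

We shall work in two settings at once. We say that a $1$-periodic function $f$
is \emph{$M$-admissible on $S$} if $f$ and its first four derivatives are
bounded by $M$ on $S$, where either $S=\R$ and $f$ is real and $C^4$, or $S$ is
a closed horizontal strip and $f$ is holomorphic near $S$. In the second case
$x$ and $h$ are complex and $D$ is defined by \eqref{D}.

\begin{Lemma}\label{expansion}
If $f$ is $M$-admissible on $S$, then for $x,x+h\in S$ and $|h|$ small in terms
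of $M$,
\[
D(x,h)=\frac{h^3}{24}+h^5Q(x,h),
\]
where $Q$ and its derivatives of order at most two are bounded in terms of $M$.
\end{Lemma}

\begin{proof}
The function $E(x,h)=\cD(h,f(x+h\,\cdot))$ has bounded derivatives up to order
four. By Lemma \ref{kernel} and the evenness of $\cD$ in $h$,
\[
E(x,0)=\frac1{24},\qquad \p_hE(x,0)=f'(x)\int_0^1vK(v)\,dv=0 .
\]
So we can take $Q(x,h)=\int_0^1(1-t)(\p_h^2E)(x,th)\,dt$.
\end{proof}

We close this section with a standard fact.

\begin{Lemma}\label{glancing}
Let $\Omega$ be a table and $L>0$. There is $C$ such that for large $q$, every
orbit of type $(p,q)$ and length at most $L$ advances by at most $C/q$ along the
boundary at each step. In particular $p$ is bounded and the length of the orbit
is $p\ell-O(q^{-2})$.
\end{Lemma}

\begin{proof}
A chord that meets the boundary at a small angle $\vartheta$, at a point of
curvature $\kappa$, has length $2\vartheta/\kappa+O(\vartheta^2)$. By the law of
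reflection, a sufficiently short chord of length $l_j$ is thus followed by a
chord that goes the same way around the boundary and has length
$l_{j+1}\le l_j(1+C_1l_j)$. Start from the shortest chord, whose length is at
most $L/q$. For large $q$, induction gives $l_j\le e^{C_1L}L/q$ for all $j$. The
convention $2p\le q$ makes these short steps go forward. Each chord differs from
its arc by $O(q^{-3})$.
\end{proof}

The constants in this lemma are uniform for tables in a small $C^7$
neighbourhood of a given one.

\section{The reduced length function}

Put $\e=1/q$. In this section either $S=\R$ and $\theta$ is real, or
\[
S=\{|\im x|\le b+3\e\}\quad\text{and}\quad|\im\theta|\le b
\]
for some $b>0$. The function $f$ is $M$-admissible on $S$. Unless stated
otherwise, constants and lower bounds on $q$ depend only on $M$. In particular
they do not depend on $b$.

For a sequence with $x_{j+q}=x_j+1$ and small steps $h_j=x_{j+1}-x_j$, let
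\[
W=\sum_{j=0}^{q-1}D(x_j,h_j).
\]
For a table, $\ell-W$ is the perimeter of the inscribed polygon, so the critical
points of $W$ with $h_j>0$ are billiard orbits of type $(1,q)$. We have
\begin{equation}\label{gradient}
\frac{\p W}{\p x_j}=n_j-(m_j-m_{j-1}),\qquad
m_j:=\p_hD(x_j,h_j),\quad n_j:=\p_xD(x_j,h_j).
\end{equation}
Write
\[
x_j=\theta+j\e+u_j,\qquad h_j=\e+d_j,\qquad d_j=u_{j+1}-u_j,
\]
where $u$ is $q$-periodic with mean zero. Then $d$ has mean zero and determines
$u$, with $\|u\|\le q\|d\|$ in the maximum norm.

\begin{Lemma}\label{reduction}
For large $q$ and every $\theta$, there is a unique $d$ of mean zero with
$\|d\|\le\e^{5/2}$ for which $\p W/\p x_j$ does not depend on $j$. It is $C^1$
in $\theta$, holomorphic in the complex setting, and satisfies
\begin{equation}\label{bounds}
\|d\|+\|\p_\theta d\|\le C\e^3,\qquad\|u\|+\|\p_\theta u\|\le C\e^2 .
\end{equation}
\end{Lemma}

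\begin{proof}
Let $\Pi$ be the operator that subtracts the mean of a $q$-periodic sequence.
Let $G$ be the inverse of the backward difference on sequences of mean zero, so
that $\|G\|\le q$. By \eqref{gradient} the condition to be satisfied is
$\Pi m=G\Pi n$. By Lemma \ref{expansion},
\[
m_j=\frac{\e^2}8+\frac{\e d_j}4+\rho_j,\quad
\rho_j:=\frac{d_j^2}8+\p_h(h^5Q)(x_j,h_j),\quad
n_j=h_j^5\,\p_xQ(x_j,h_j).
\]
The condition is therefore the fixed point equation
\[
d=F(d,\theta):=\frac4\e\,(G\Pi n-\Pi\rho).
\]
On the ball $\|d\|\le\e^{5/2}$ we have $\|u\|\le\e^{3/2}$, so all the $x_j$ lie
in $S$. There $\rho$ and $\p_\theta\rho$ are $O(\e^4)$, while $n$ and
$\p_\theta n$ are $O(\e^5)$. Hence $F$ and $\p_\theta F$ are $O(\e^3)$. A
variation $\delta d$ gives $\|\delta u\|\le q\|\delta d\|$, and so
\[
\|\delta\rho\|\le C\e^{5/2}\|\delta d\|,\qquad
\|\delta n\|\le C\e^4\|\delta d\| .
\]
Thus $\|\p_dF\|\le C\e^{3/2}$. For large $q$ the map $F$ is a contraction of the
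ball into its interior, and the remaining claims follow from the implicit
function theorem.
\end{proof}

Denote this configuration by $x_j(\theta)$, and the value of $W$ on it by
\[
P(\theta)=P_q[f](\theta).
\]
By uniqueness $x_j(\theta+\e)=x_{j+1}(\theta)$, so $P$ is $\e$-periodic.
Uniqueness also shows that the real and complex constructions agree when both
apply, and that $P$ is constant if $f$ is constant. Lemma \ref{expansion} and
\eqref{bounds} give
\begin{equation}\label{leading}
P(\theta)=\frac1{24q^2}+O(q^{-4}).
\end{equation}

\begin{Lemma}\label{orbits}
Consider the real setting and let $C_0\ge2$. For $q$ large in terms of $M$ and
$C_0$, the critical points of $W$ with $0<h_j\le C_0\e$ are exactly the
configurations $x_j(\theta)$ with $P'(\theta)=0$. Consequently, for every table
and all sufficiently large $q$,
\begin{equation}\label{width}
t_q=\ell-\max P,\qquad T_q=\ell-\min P,\qquad\Delta_q=\osc P,
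\end{equation}
where $\osc$ denotes the maximum minus the minimum over $\R$.
\end{Lemma}

\begin{proof}
Let $\lambda(\theta)$ be the common value of the $\p W/\p x_j$ at $x_j(\theta)$.
Since $u$ has mean zero, $P'=q\lambda$. So $x_j(\theta)$ is critical for $W$ if
and only if $P'(\theta)=0$.

Conversely, take a critical point with $0<h_j\le C_0\e$. By \eqref{gradient},
$m_j-m_{j-1}=O(\e^5)$, so $m_j-m_i=O(\e^4)$ for all $i,j$. As
$m_j=h_j^2/8+O(\e^4)$, we get $h_j^2-h_i^2=O(\e^4)$. The mean of the $h_j$ is
$\e$, so comparison with the largest of them gives $h_j=\e+O(\e^3)$. Let
$\theta$ be the mean of $x_j-j\e$. By the uniqueness in Lemma \ref{reduction},
the configuration is $x_j(\theta)$.

In a table every orbit of type $(1,q)$ has length less than $\ell$. Lemma
\ref{glancing} therefore provides a suitable $C_0$, and \eqref{width} follows.
\end{proof}

\section{The oscillation of the reduced length function}

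We compare $P_q[f]$ with the linear expression
\begin{equation}\label{linear}
\begin{split}
\cM_qf(\theta)&:=\e^3\sum_{j=0}^{q-1}\int_0^1K(v)f\big(\theta+(j+v)\e\big)\,dv\\
&=-\frac3{4\pi^2q^2}\sum_{n\ne0}\frac{\hat f(nq)}{n^2}\,e^{2\pi inq\theta}.
\end{split}
\end{equation}
The second equality follows from Lemma \ref{kernel}. Let $B_j$ be the set of
points of $S$ within distance $2\e$ of $\theta+j\e$. It is an interval in the
real setting and a disc in the complex one. Put
\[
N_\theta(r):=\e\sum_{j=0}^{q-1}\sup_{B_j}\big(|r|+\e|r'|\big).
\]

\begin{Lemma}\label{increment}
If $g$ and $g+r$ are $M$-admissible on $S$, then for large $q$
\[
\big|P_q[g+r](\theta)-P_q[g](\theta)-\cM_qr(\theta)\big|\le C\e^3N_\theta(r).
\]
\end{Lemma}

\begin{proof}
The functions $g_t=g+tr$, $0\le t\le1$, are $M$-admissible, and the
configuration of Lemma \ref{reduction} is $C^1$ in $t$. Its motion does not
contribute to the derivative of $P_q[g_t](\theta)$, because $\p W/\p x_j$ is
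independent of $j$ and $\sum_j\p_tu_j=0$. By \eqref{D} and \eqref{density},
\[
\frac d{dt}P_q[g_t](\theta)=\sum_{j=0}^{q-1}h_j^3\int_0^1
K\big(h_j,g_t(x_j+h_j\,\cdot);v\big)\,r(x_j+vh_j)\,dv .
\]
The function $g_t(x_j+h_j\,\cdot)$ is within $O(\e)$ of a constant, so the
kernel equals $K(v)+O(\e)$ by Lemma \ref{kernel}. By \eqref{bounds},
\[
h_j^3=\e^3\big(1+O(\e^2)\big),\qquad x_j+vh_j=\theta+(j+v)\e+O(\e^2).
\]
Hence the $j$-th term differs from the $j$-th term of $\cM_qr(\theta)$ by at
most $C\e^4\sup_{B_j}(|r|+\e|r'|)$. Now sum over $j$ and integrate in $t$.
\end{proof}

Modulo $1$, the sets $B_j$ have bounded overlap. In the real setting the
inequality $\sup_J|g|\le|J|^{-1}\int_J|g|+\int_J|g'|$ on an interval $J$ gives
\begin{equation}\label{Nreal}
N_\theta(r)\le C\big(\|r\|_{L^2}+\e\|r'\|_{L^2}+\e^2\|r''\|_{L^2}\big).
\end{equation}
In the complex setting, Cauchy's estimates bound the supremum over $B_j$ by a
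constant times the mean of $|r|$ over the concentric disc of radius $3\e$.
Therefore
\begin{equation}\label{Ncomplex}
N_\theta(r)\le C\sup_{|y|\le b+3\e}\|r(\cdot+iy)\|_{L^2(\R/\Z)} .
\end{equation}

We can now prove the main estimate.

\begin{Proposition}\label{key}
For every $M$ there are $q_M$ and $C_M$ with the following property. If $\omega$
is any weight and $f$ is real with $\|f\|_\omega\le M$, then
\[
\osc\big(P_q[f]-\cM_qf\big)\le C_M\,q^{-8}e^{-\omega(q)}
\qquad\text{for all }q\ge q_M .
\]
\end{Proposition}

\begin{proof}
All constants below depend only on $M$. For $\nu\ge0$ let $f_\nu$ be the part of
the Fourier series of $f$ with $|k|<2^{-\nu}q$. It is constant for large $\nu$.
Put $R[g]=P_q[g]-\cM_qg$. Then
\begin{equation}\label{telescope}
R[f]=\big(R[f]-R[f_0]\big)+\sum_{\nu\ge0}\big(R[f_\nu]-R[f_{\nu+1}]\big)
+\text{const},
\end{equation}
and the sum is finite.

We estimate the first term on the real line. By the Cauchy--Schwarz inequality,
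\begin{equation}\label{wiener}
\sum_k(1+|k|)^4e^{\omega(|k|)}|\hat f(k)|\le C,
\end{equation}
so $f$ and $f_0$ are $C$-admissible on $\R$. The function $r=f-f_0$ has only
frequencies $|k|\ge q$, and $\omega$ is non-decreasing. Hence the right side of
\eqref{Nreal} is at most $Cq^{-5}e^{-\omega(q)}$, and Lemma \ref{increment}
gives
\begin{equation}\label{high}
\sup_\R\big|R[f]-R[f_0]\big|\le Cq^{-8}e^{-\omega(q)} .
\end{equation}

We estimate the $\nu$-th term of the sum in the complex setting, with
\[
b=b_\nu:=\frac{\omega(q)}{2\pi q}+\frac{2^\nu}q .
\]
Concavity gives $|k|\,\omega(q)/q\le\omega(|k|)$ for $|k|\le q$. Thus
\[
2\pi|k|(b_\nu+3\e)\le\omega(|k|)+8\pi\qquad\text{for }|k|<2^{-\nu}q .
\]
Together with \eqref{wiener}, this shows that $f_\nu$ and $f_{\nu+1}$ are
$C$-admissible on the strip $|\im x|\le b_\nu+3\e$, with $C$ independent of
$\nu$, $q$ and $\omega$. Their difference $r_\nu=f_\nu-f_{\nu+1}$ has
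frequencies $2^{-\nu-1}q\le|k|<2^{-\nu}q$, so the same inequality gives
\[
\|r_\nu(\cdot+iy)\|_{L^2}\le C(2^\nu/q)^5\qquad\text{for }|y|\le b_\nu+3\e .
\]
By Lemma \ref{increment} and \eqref{Ncomplex}, the holomorphic function
$R[f_\nu]-R[f_{\nu+1}]$ is bounded by $C2^{5\nu}q^{-8}$ on
$|\im\theta|\le b_\nu$.

This function is $\e$-periodic, so its only frequencies are the multiples $nq$.
Shifting the contour bounds the corresponding coefficient by
$C2^{5\nu}q^{-8}e^{-2\pi|n|qb_\nu}$. Since $2\pi qb_\nu=\omega(q)+2\pi2^\nu$,
summing over $n\ne0$ yields
\[
\osc\big(R[f_\nu]-R[f_{\nu+1}]\big)
\le C\,2^{5\nu}e^{-2\pi2^\nu}\,q^{-8}e^{-\omega(q)} .
\]
This is summable in $\nu$. With \eqref{telescope} and \eqref{high}, it proves
the proposition.
\end{proof}

Let $f$ come from a table and suppose that $\|f\|_\omega\le M$. A non-constant
Fourier coefficient of a real function is bounded by its oscillation. So
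\eqref{width}, \eqref{linear} and Proposition \ref{key} give
\begin{align}
|\hat f(q)|&\le Cq^2\Delta_q+C_M\,q^{-6}e^{-\omega(q)},\label{lower}\\
q^2\Delta_q&\le C\sum_{n\ge1}n^{-2}|\hat f(nq)|+C_M\,q^{-6}e^{-\omega(q)},
\label{upper}
\end{align}
after enlarging $C_M$. Here $C$ is absolute. The inequalities hold for all $q$
above a threshold that depends on $M$ and the table, but not on $\omega$.

\section{Proof of Theorems \ref{main} and \ref{weighted}}

Inequality \eqref{lower} presupposes a bound on the norm that we want to
estimate. Its uniformity in the weight lets us remove this assumption by a
continuity argument.

\begin{Proposition}\label{bootstrap}
Let $\Omega$ be a table and let $\omega_0$ be a weight with
$\|f\|_{\omega_0}<\infty$.
\begin{enumerate}
\item[(i)] We have $\sum_qq^{14}e^{2\omega_0(q)}\Delta_q^2<\infty$.
\item[(ii)] Suppose that
$\sum_qq^{14}e^{2\omega_0(q)+2\omega_1(q)}\Delta_q^2<\infty$ for a weight
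$\omega_1$. Then there is $\delta>0$ such that $\|f\|_{\tilde\omega}<\infty$,
where
\[
\tilde\omega(t)=\omega_0(t)+\min\{\omega_1(t),\delta t\}.
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) By \eqref{upper} and the monotonicity of $\omega_0$, for large $q$
\[
q^7e^{\omega_0(q)}\Delta_q
\le C\sum_{n\ge1}n^{-2}(nq)^5e^{\omega_0(nq)}|\hat f(nq)|+C_Mq^{-1}.
\]
The right side is square summable in $q$ by Minkowski's inequality.

(ii) Fix $M=e\|f\|_{\omega_0}+2$. Let $q_0$ be a large integer, above the
threshold in \eqref{lower} for this $M$. For $\tau\ge0$ define
\[
\omega^\tau(t)=\omega_0(t)+\min\{\omega_1(t),\,t/q_0,\,\tau\}.
\]
This is a weight, and $\omega_0\le\omega^\tau\le\omega_0+\tau$. By dominated
convergence, $\tau\mapsto\|f\|_{\omega^\tau}$ is finite and continuous. It is
less than $M-1$ at $\tau=0$.

Suppose that $\|f\|_{\omega^\tau}\le M$. The modes with $|k|<q_0$ contribute at
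most $e\|f\|_{\omega_0}=M-2$ to this norm. To the other modes we apply
\eqref{lower} with the weight $\omega^\tau$, using $|\hat f(-q)|=|\hat f(q)|$.
This gives
\[
\|f\|_{\omega^\tau}\le M-2
+C\Big(\sum_{q\ge q_0}q^{14}e^{2\omega_0(q)+2\omega_1(q)}\Delta_q^2\Big)^{1/2}
+C\,C_M\Big(\sum_{q\ge q_0}q^{-2}\Big)^{1/2}.
\]
Choose $q_0$, independently of $\tau$, so that the last two terms add up to at
most $1$. Then $\|f\|_{\omega^\tau}\le M$ implies $\|f\|_{\omega^\tau}\le M-1$.
By continuity the latter bound holds for every $\tau$. Letting $\tau\to\infty$
proves the claim with $\delta=1/q_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weighted}]
One direction is Proposition \ref{bootstrap}(i). For the other, apply part (ii)
with $\omega_0=0$ and $\omega_1=\omega$. Since $\omega(t)=o(t)$, we have
$\tilde\omega(t)=\omega(t)$ for large $t$.
\end{proof}

To treat the unmarked spectrum we need to describe it for an analytic table.

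\begin{Lemma}\label{structure}
Let $\Omega_0$ be an analytic table of perimeter $\ell_0$. Every accumulation
point of $\cL(\Omega_0)$ has the form $p\ell_0$ with $p\ge1$ an integer. For
each $p$ there are $a,c>0$ such that the points of
$\cL(\Omega_0)\setminus\{p\ell_0\}$ close to $p\ell_0$ are covered by intervals
$J_n$, with $n$ large, satisfying
\[
|J_n|=O(e^{-an}),\qquad
t=p\ell_0-cn^{-2}+O(n^{-4})\quad\text{for }t\in J_n .
\]
\end{Lemma}

\begin{proof}
The orbits with $n$ reflections are the critical points of the perimeter on the
open subset of $(\p\Omega_0)^n$ where consecutive vertices are distinct. The set
of their lengths is bounded and subanalytic, and it has measure zero by Sard's
theorem. It is therefore finite. By Lemma \ref{glancing}, lengths can thus
accumulate only at the points $p\ell_0$. Moreover, those in a small punctured
neighbourhood of $p\ell_0$ come from orbits of type $(p,n)$ with $n$ large and
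steps $O(1/n)$.

Normalize $\Omega_0$ as in the introduction and let $f$ be its function. The
boundary traversed $p$ times and dilated by $p^{-3}$ is the curve \eqref{curve}
associated with $g(x)=f(px)+\log p$. By Lemma \ref{orbits}, the lengths in
question lie in
\[
J_n:=p\ell_0-p^3P_n[g](\R).
\]
The position of $J_n$ is given by \eqref{leading}. Since $g$ is analytic,
$\|g\|_\omega<\infty$ for some weight $\omega(t)=at$ with $a>0$. The bound on
$|J_n|$ follows from \eqref{linear} and Proposition \ref{key}.
\end{proof}

\begin{Lemma}\label{unmarked}
Let $\Omega$ be a table and $\Omega_0$ an analytic table. If the numbers $t_q$
and $T_q$ of $\Omega$ belong to $\cL(\Omega_0)$ for all large $q$, then the
widths of $\Omega$ decay exponentially.
\end{Lemma}

\begin{proof}
By \eqref{leading} and \eqref{width}, after undoing the normalization, both
$t_q$ and $T_q$ equal $\ell-c'q^{-2}+O(q^{-4})$ with the same $c'>0$. So $\ell$
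is an accumulation point of $\cL(\Omega_0)$, and $\ell=p\ell_0$ for some $p$. By
Lemma \ref{structure}, for large $q$ we have $t_q\in J_n$ and $T_q\in J_{n'}$,
where $n$ and $n'$ are comparable to $q$. If $n\ne n'$, the distance between
these intervals is at least a positive constant times $q^{-3}$. But
$T_q-t_q=O(q^{-4})$. Hence $n=n'$ for large $q$, and $\Delta_q\le|J_n|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1)$\Rightarrow$(3): Take $\Omega_0=\Omega$.

(3)$\Rightarrow$(2): This follows from Lemma \ref{unmarked}.

(2)$\Rightarrow$(1): Apply Proposition \ref{bootstrap}(ii) with $\omega_0=0$ and
$\omega_1(t)=at/2$. The Fourier coefficients of $f$ then decay exponentially, so
$f$ is analytic. Hence \eqref{curve} is a regular analytic parametrization of
$\p\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{integrable}]
By \eqref{bounds}, the map $\theta\mapsto x_0(\theta)$ is a bijection of $\R$
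for large $q$. The hypothesis and Lemma \ref{orbits} then show that every
$\theta$ is a critical point of $P$. Hence $\Delta_q=0$ for all large $q$, and
Theorem \ref{main} applies.
\end{proof}

\begin{Remark}
The rate of decay of $\Delta_q$ alone does not give the width of the strip of
analyticity of $f$, since $\Delta_q=0$ for large $q$ in every ellipse. It does
so when the nearest complex singularity is mild. Suppose that $\|f\|_\omega$ is
finite for $\omega(t)=at$, but not for any steeper linear weight. Then the two
parts of Proposition \ref{bootstrap}, with $\omega_0(t)=at$, give
$\limsup_qq^{-1}\log\Delta_q=-a$.
\end{Remark}

\section{Proof of Theorem \ref{laplace}}

Let $w_\Omega(t)=\sum_j\cos(t\sqrt{\lambda_j})$ be the wave trace of the
Dirichlet Laplacian. We use three known results.

\smallskip
(a) For a smooth table, the singular support of $w_\Omega$ in $(0,\infty)$ is
contained in $\cL(\Omega)$ \cite{AM}.

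\smallskip
(b) Let $\Omega$ be a smooth table satisfying (N), and let $q$ be large. Near
$[t_q,T_q]$ the trace $w_\Omega$ equals, up to a smooth function, the real part
of a non-zero constant multiple of
\[
I(t)=\int_{\p\Omega}\int_0^\infty
e^{i\xi(t-L_q(s))}\,\xi^{1/2}a(t,s,\xi)\,d\xi\,ds .
\]
Here $L_q$ is a smooth function whose critical values are the lengths of the
orbits of type $(1,q)$, and $a$ is a classical symbol of order zero with
positive principal part $a_0(t,s)$. See \cite[Section 6]{MM}, and also
\cite{HZ}.

\smallskip
(c) The heat invariants of a smooth planar domain determine its area, perimeter
and Euler characteristic. Each Sobolev norm of the curvature, as a function of
arc length, is bounded in terms of finitely many of them \cite{Me,OPS}.

\smallskip
In \cite{MM,HZ} singularities are extracted from (b) by means of a lemma of
Soga. For the two extreme lengths the following direct argument suffices.

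\begin{Lemma}\label{singular}
If $\Omega$ is a smooth table satisfying {\rm (N)}, then $t_q$ and $T_q$ belong
to the singular support of $w_\Omega$ for all large $q$.
\end{Lemma}

\begin{proof}
The wave front sets of $I$ and $\bar I$ lie in opposite half-lines of
frequencies. So it is enough to show that $I$ is singular at $t_q=\min L_q$ and
at $T_q=\max L_q$. For $t>T_q$ close to $T_q$, the inner integral equals
\[
\Gamma(\tfrac32)e^{3\pi i/4}a_0(t,s)\,(t-L_q(s))^{-3/2}
+O\big((t-L_q(s))^{-1/2}\big).
\]
The leading term has constant phase, and therefore
\[
|I(t)|\ge c\int_{\p\Omega}(t-L_q(s))^{-3/2}\,ds-C
\]
for some $c>0$. Near a maximum point $s_0$ we have
$T_q-L_q(s)=O((s-s_0)^2)$, so the right side tends to infinity as
$t\downarrow T_q$. The same argument applies as $t\uparrow t_q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{laplace}]
(1) We have $w_\Omega=w_{\Omega_0}$. By Lemma \ref{singular} and (a), the
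numbers $t_q$ and $T_q$ of $\Omega$ lie in $\cL(\Omega_0)$ for large $q$. Lemma
\ref{unmarked} and Theorem \ref{main} show that $\p\Omega$ is analytic.

(2) Consider a sequence of analytic tables converging in $C^\infty$ to the unit
disc, and let $\Omega_n$ be isospectral to the $n$-th of them. By (1), it
suffices to show that $\Omega_n$ is a table satisfying (N) for large $n$.

By (c), the $\Omega_n$ are simply connected and their curvatures are bounded in
every $C^k$. After rigid motions, each subsequence of the boundaries therefore
has a further subsequence converging in $C^\infty$ to a closed curve of length
$2\pi$ and signed area $\pi$. By the equality case of the isoperimetric
inequality, this curve is a unit circle. Thus $\Omega_n$ tends to the disc in
$C^\infty$, and it is a table for large $n$.

Suppose that (N) fails along a subsequence. Then each of these tables has an
orbit shorter than its perimeter and of type $(p,q)$ with $2\le p\le q/2$. By
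Lemma \ref{glancing}, whose constants are uniform in $n$, the periods $q$ are
bounded. Passing to a further subsequence, we may fix $(p,q)$. The billiard maps
converge uniformly on the closed phase annulus, so in the limit we obtain an
orbit of type $(p,q)$ in the unit disc, of length at most $2\pi$. However, such
an orbit has length
\[
2q\sin(\pi p/q)\ge4p\ge8 .
\]
This contradiction completes the proof.
\end{proof}

\end{document}
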